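# Integrability of Discontinuous Almost Complex Structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Newlander–Nirenberg theorem in dimension $2n$ for bounded almost complex structures of class $H^{s,p}$, with $s\ge 1/2$ and $sp\ge 2n$. No continuity is assumed, and the condition $sp\ge 2n$ is sharp. Below this threshold we prove partial integrability. A formally integrable almost Kähler structure of class $L^\infty\cap H^{1,p}$, with $p$ close to $2n$, has holomorphic coordinates off a closed set of dimension at most $2n-p$. For $n\le 3$ a taming form suffices.

## 1. Introduction

Let $\Omega\subset\mathbb R^{2n}$ be open, $n\ge2$, and let $J$ be a bounded measurable field of endomorphisms with $J^2=-I$. Let $\pi$ denote the projection of complex forms onto forms of type $(0,q)$. A function $f$ is holomorphic if $\bar\partial f:=\pi\,df$ vanishes. A *holomorphic chart* is a homeomorphism from an open subset of $\Omega$ onto an open subset of $\mathbb C^n$ whose components are holomorphic and belong to $H^{1,P}_{\rm loc}$ for some $P>2n$. We call $J$ *integrable* if such charts cover $\Omega$, and *formally integrable* if

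$$N(X,Y)=[X,Y]-[JX,JY]+J[X,JY]+J[JX,Y]\tag{1.1}$$

vanishes as a distribution for all smooth $X,Y$.

Newlander and Nirenberg [NN] showed that the second property implies the first for smooth $J$. The case $J\in C^{1+\varepsilon}$ is in [NW] and [Mal]. Hill and Taylor [HT] reached

$$J\in C^r\cap H^{s,p},\qquad 0<r<s,\quad r+s>1,\quad sp>2n.\tag{1.2}$$

Later work on elliptic and complex Frobenius structures, such as [St] and [Y], also assumes Hölder continuity. In contrast, Morrey's theorem [Mor] for $n=1$ requires no continuity. Our first result removes the Hölder condition from (1.2) and reaches both endpoints.

**Theorem 1.1.** *Let $s\ge1/2$ and $1<p<\infty$. If $sp\ge 2n$, every formally integrable $J\in L^\infty\cap H^{s,p}$ is integrable. If $sp<2n$, this statement is false.*

At $sp=2n$ the structure may have discontinuities of any size, but its mean oscillation on small balls tends to zero. For $sp<2n$ even this fails. Our second result applies in that range, with no smallness hypothesis.

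**Theorem 1.2.** *For each $K\ge1$ there is $p_0=p_0(n,K)<2n$ with the following property. Let $p_0<p<2n$, and let $J\in H^{1,p}$ be formally integrable. Suppose there is a closed real 2-form $\omega\in H^{1,p}$ such that, almost everywhere,*

$$|J|\le K,\qquad|\omega|\le K,\qquad \omega(X,JX)\ge K^{-1}|X|^2 .\tag{1.3}$$

*If $n\ge4$, suppose also that $\omega$ is $J$-invariant. Then $J$ is integrable on $\Omega\setminus E$, where $E$ is relatively closed and $\mathcal H^{2n-p}(E)=0$.*

In particular $J$ is a complex structure on an open dense set of full measure. The set $E$ can be nonempty; see §6.

We first explain why (1.1) makes sense in Theorem 1.1. Put $m=2n$. By Sobolev embedding, $s\ge1/2$ and $sp\ge m$ imply $J\in H^{1/2,2m}_{\rm loc}$. Set

$$\Lambda=(-\Delta)^{1/4},\qquad [a]=\|\Lambda a\|_{L^{2m}(\mathbb R^m)} .$$

This seminorm is invariant under dilations and dominates the BMO seminorm. For bounded $a$ and smooth $\Phi$ one has $[\Phi(a)]\le C[a]$.

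**Lemma 1.3.** *Let $a$ be bounded and constant outside a compact set, with $[a]<\infty$. Let $Z$ be a Fourier multiplier with a smooth symbol homogeneous of degree $0$. For $2\le r<2m$, the operators*

$$\Lambda a\Lambda^{-1}-a,\qquad \Lambda^{-1}a\Lambda-a,\qquad aZ-Za\tag{1.4}$$

*have norm at most $C[a]$ on $L^r$. For the third operator $r=2m$ is also allowed.*

*Proof.* For $1<r<2m$ and $1/r^*=1/r-1/(2m)$, the fractional Leibniz rule ([KPV], [Li]) and Sobolev's inequality give

$$\|\Lambda(af)-a\Lambda f\|_{L^r}\le C[a]\,\|f\|_{L^{r^*}}\le C[a]\,\|\Lambda f\|_{L^r}.$$

This treats the first operator, and duality treats the second. The third bound is the commutator theorem of [CRW]. ∎

Thus $H^{\pm1/2,r}_{\rm loc}$ are modules over the algebra $L^\infty\cap H^{1/2,2m}_{\rm loc}$, and (1.1) is defined. The usual computation, which uses only Leibniz' rule and $J^2=-I$, shows that $N=0$ is equivalent to

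$$\pi\,d\vartheta_i=0,\qquad \vartheta_i=(I-\pi)\,dx_i,\quad 1\le i\le m.\tag{1.5}$$

*Remark 1.1.* Holomorphic charts are compatible. Let $F$ be one, let $f\in H^{1,P}$ be holomorphic, and let $\psi$ be a test form of type $(n,n-1)$ on the image of $F$. Then $df\wedge F^*\psi=0$. Hence $\int (f\circ F^{-1})\,d\psi=0$, so $f\circ F^{-1}$ is holomorphic.

*Remark 1.2.* Theorem 1.2 leaves several questions open. We do not determine the best $p_0$. We also do not know whether $J$-invariance of $\omega$ is needed for $n\ge4$, or whether $E$ is always empty for $n=2$.

The paper is organized as follows. In §2 we prove an approximate Dolbeault lemma. In §3 we turn it into exact coordinates by deforming a Koszul complex, which proves the positive part of Theorem 1.1. The proof of Theorem 1.2 is independent of this. In §4 we use Malgrange's change of variables to find a sphere on which $J$ induces a regular CR structure. In §5 we construct coordinates on that sphere and extend them inside. Section 6 contains the examples.

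## 2. Preliminaries

Let $J\in L^\infty\cap H^{1/2,2m}_{\rm loc}$ be formally integrable near $0$. Write $\mathbb B_\rho(x)$ for balls, omitting $x$ when it is $0$. Let $J_\rho$ be the mean of $J$ over $\mathbb B_\rho$, let $\chi\in C_0^\infty(\mathbb B_1)$ equal $1$ near $0$, and put

$$\widetilde J=J_\rho+\chi(x/\rho)(J-J_\rho).$$

The Poincaré inequality $\|a-\operatorname{mean}a\|_{H^{1/2,2m}(\mathbb B_1)}\le C[a]$ and dilation invariance bound $[\widetilde J]$ by a local $H^{1/2,2m}$ norm of $J$, uniformly in $\rho$. For smooth matrix fields, $[\widetilde J]\to0$ as $\rho\to0$. By density the same holds for $J$.

Hence, given $\varepsilon>0$, a dilation and a bounded linear change of variables reduce us to

$$\widetilde J=J\ \text{ on }\mathbb B_1,\qquad[\widetilde J]\le\varepsilon,\qquad \|J-J_0\|_{H^{1/2,2m}(\mathbb B_1)}\le\varepsilon .\tag{2.1}$$

Here $J_0$ is the standard structure, with projection $\pi_0$. In §§2–3, constants are independent of $\varepsilon$.

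For $q\ge1$ put $r_q=2m/(q+1)$ and $Y^q=H^{1/2,r_q}(\mathbb B_1)$. Put $Y^0=L^\infty\cap H^{1/2,2m}(\mathbb B_1)$. Sobolev embedding and the fractional Leibniz rule give

$$Y^q\subset L^{2m/q},\qquad Y^q\cdot Y^{q'}\subset Y^{q+q'}\quad(q+q'\le m).\tag{2.2}$$

**Lemma 2.1.** *If $\gamma$ is a $q$-form with coefficients in $Y^q$, $1\le q\le n$, then $\pi d(\pi\gamma)=\pi d\gamma$ in $H^{-1/2,r_q}$.*

*Proof.* Write $\gamma-\pi\gamma=\sum\vartheta_i\wedge\gamma_i$ with $\gamma_i\in Y^q$. The map $\gamma_i\mapsto\pi d(\vartheta_i\wedge\gamma_i)$ is continuous into $H^{-1/2,r_q}$. By (1.5) it vanishes on smooth forms, which are dense. ∎

For $q\ge1$, let $X^q$ consist of the forms $v=\pi\gamma$, where $\gamma\in Y^q$ is a $q$-form with $d\gamma\in Y^{q+1}$. Set $\bar\partial v=\pi dv$ and

$$\|v\|=\|v\|_{Y^q}+\|\bar\partial v\|_{Y^{q+1}}.$$

Let $X^0=H^{3/2,m}(\mathbb B_1)\subset H^{1,2m}(\mathbb B_1)$, with its usual norm. By (2.2) and Lemma 2.1, $X=\bigoplus_{q=0}^n X^q$ is a normed graded commutative algebra, and $\bar\partial$ is a bounded derivation with $\bar\partial^2=0$. Also

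$$\|\bar\partial z_j\|\le C\varepsilon.\tag{2.3}$$

We now construct a parametrix, using commutators in the manner of [CFL]. For $\xi\in\mathbb R^m\setminus0$, let $\iota(J,\xi)$ be contraction with the vector

$$(\xi+iJ\xi)/(|\xi|^2+i\,\xi\cdot J\xi).$$

This is defined for every real matrix $J$. When $J^2=-I$,

$$\pi(\xi\wedge)\,\iota\,\pi+\pi\,\iota\,\pi(\xi\wedge)\pi=\pi.\tag{2.4}$$

Expand $\iota(J,\xi)=\sum\mu_l(\xi)a_l(J)$ in spherical harmonics $\mu_l$, extended to be homogeneous of degree $-1$. The $a_l$ and their derivatives decrease rapidly in $l$. Put

$$T=-i\sum\mu_l(D)\,a_l(\widetilde J).$$

By Lemma 1.3, $T$ gains one derivative on the homogeneous spaces $\dot H^{\pm1/2,r_q}$, for $1\le q\le n$.

**Lemma 2.2.** *If $v\in Y^q$ is a $(0,q)$-form with compact support in $\mathbb B_1$, $1\le q\le n$, then*

$$v=\pi dTv+\pi T\pi dv+Rv,\qquad\|Rv\|_{Y^q}\le C\varepsilon\|v\|_{Y^q}.\tag{2.5}$$

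*If $\varepsilon$ is small and $h\in H^{1,2m}$ has compact support in $\mathbb B_1$, then*

$$\|dh\|_{L^{2m}}\le C\|\bar\partial h\|_{L^{2m}}.\tag{2.6}$$

*Proof.* Extend $\pi$ to $\mathbb R^m$ as a polynomial in $\widetilde J$, and conjugate $\pi-\pi dT\pi-\pi T\pi d\pi$ by $\Lambda$. We obtain a rapidly convergent sum of products. The factors are multipliers of order zero and operators $\Lambda^{\pm1}a(\widetilde J)\Lambda^{\mp1}$.

By Lemma 1.3, all scalar factors commute modulo $O(\varepsilon)$ on $L^{r_q}$, and both types of the latter factors equal $a(\widetilde J)$ modulo $O(\varepsilon)$. So, modulo $O(\varepsilon)$ on $\dot H^{1/2,r_q}$, the original operator is $\sum Z_l\,b_l(\widetilde J)$. Here $\sum Z_l(\xi)b_l(J)$ is the spherical harmonic expansion of the difference of the two sides of (2.4). Each $b_l(\widetilde J)$ vanishes on $\mathbb B_1$, which gives (2.5).

Next apply the same argument on $L^{2m}$, without conjugation, to $(I-dT\pi)\mathbb P$, where $\mathbb P$ is the Fourier projection onto gradients. It gives $\|dh-dT\bar\partial h\|_{L^{2m}}\le C\varepsilon\|dh\|_{L^{2m}}$, hence (2.6). ∎

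**Lemma 2.3.** *Fix $\rho\in(0,1]$. For $v\in X^q$, $1\le q\le n$, there is $h\in X^{q-1}$ with $\|h\|\le C\|v\|$ and*

$$\|v-\bar\partial h\|_{Y^q(\mathbb B_{\rho/4})}\le C\big(\|\bar\partial v\|_{Y^{q+1}(\mathbb B_\rho)}+\varepsilon\|v\|\big).\tag{2.7}$$

*Proof.* Let $b$ be the quantity in parentheses. Take $\chi\in C_0^\infty(\mathbb B_\rho)$ equal to $1$ near $\overline{\mathbb B}_{\rho/2}$, and apply (2.5) to $\chi v$. Since $Y^{q+1}\subset L^{r_q}$, we get on $\mathbb B_{\rho/2}$

$$v=\pi dh_0+\pi w+e,\qquad h_0=T(\chi v),\quad w=T(\bar\partial\chi\wedge v),\quad\|e\|_{Y^q}\le Cb .$$

Here $\|h_0\|_{H^{3/2,r_q}}\le C\|v\|$. The kernels of the $\mu_l(D)$ are smooth off the diagonal, so $\|w\|_{C^k(\mathbb B_{\rho/2})}\le C_k\|v\|$ for every $k$.

Lemma 2.1 gives $\pi dw=\bar\partial v-\pi de$. Together with (2.1), this yields

$$\|\pi_0dw\|_{H^{-1/2,r_q}(\mathbb B_{\rho/2})}\le Cb.$$

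Now use the classical $\bar\partial$-homotopy formula for a ball, averaged over radii strictly between $\rho/4$ and $\rho/2$. Its kernel is a truncated Bochner–Martinelli–Koppelman kernel plus a smooth kernel, so it gains one derivative in all Sobolev spaces. On $\mathbb B_{\rho/4}$ it gives

$$\pi_0w=\pi_0dh_1+e',\qquad \|h_1\|_{C^3}\le C\|v\|,\quad \|e'\|_{Y^q}\le Cb.$$

By (2.1), $(\pi-\pi_0)(w-dh_1)$ has $Y^q$ norm at most $C\varepsilon\|v\|$. Extend $h_1$ to $\mathbb B_1$ and take $h=\pi(h_0+h_1)$. ∎

## 3. Deformation of the Koszul complex

Lemma 2.3 cannot simply be iterated, since it shrinks the ball. We avoid this loss by working in a Koszul complex, which is exact away from one point for algebraic reasons. Twisted Koszul differentials appear in [TT], and the use of a Bianchi identity below follows Kuranishi [Ku].

Adjoin to $X$ odd variables $e_1,\dots,e_n$ of degree $-1$, and write $\partial_l=\partial/\partial e_l$. For an $n$-tuple $S$ of elements of degree $0$, set

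$$Q_S=\bar\partial+\sum_l S_l\,\partial_l,\qquad \mathcal E_j(S)=Q_SS_j .$$

Then $Q_S^2$ is a derivation that vanishes on $X$ and sends $e_j$ to $\mathcal E_j$. Hence

$$Q_S^2=\sum_l\mathcal E_l\,\partial_l,\qquad Q_S\mathcal E_j=\sum_l\mathcal E_l\,\partial_lS_j .\tag{3.1}$$

Let $Q=Q_z$. By (2.3), $Q^2$ has norm $O(\varepsilon)$.

**Lemma 3.1.** *If $V$ has degree $1$, there is $W$ of degree $0$ such that*

$$\|W\|\le C\|V\|,\qquad\|V-QW\|\le C\big(\|QV\|+\varepsilon\|V\|\big).\tag{3.2}$$

*Proof.* Call a term *negligible* if its norm is at most a constant times $\|QV\|+\varepsilon\|V\|$. We may replace $V$ by $V-QW$, with $\|W\|\le C\|V\|$, a bounded number of times. Each time $QV$ remains negligible.

Write $V=\sum_{q=1}^nV^q$, where $V^q$ has coefficients in $X^q$ and contains $q-1$ of the $e_l$. The part of $QV$ with coefficients in $X^{q+1}$ is

$$\bar\partial V^q+\sum z_l\partial_lV^{q+1}.$$

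Suppose $V^{q+1}$ is negligible on $\mathbb B_\rho$, as it is for $q=n$ and $\rho=1$. Then so is $\bar\partial V^q$. Lemma 2.3 gives $h$ such that $V^q-\bar\partial h$ is negligible on $\mathbb B_{\rho/4}$. Subtracting $Qh$ changes only $V^q$ and $V^{q-1}$.

After $n$ steps, $V$ and $\bar\partial V$ are negligible on a fixed ball about $0$. Discarding a negligible term $\chi V$, we may assume that $V$ vanishes on a fixed smaller ball.

Let $\beta=\sum\bar z_le_l/|z|^2$, modified smoothly inside that ball. Near the support of $V$ we have $Q\beta=1+\bar\partial\beta$. This is invertible because $\bar\partial\beta$ is nilpotent. Since $Q(Q\beta)=O(\varepsilon)$, the element $\beta'=\beta(1+\bar\partial\beta)^{-1}$ satisfies $Q\beta'=1+O(\varepsilon)$ there. Therefore $V-Q(\beta'V)$ is negligible. ∎

**Lemma 3.2.** *There is $\tau>0$ such that, for small $\varepsilon$, there is a holomorphic map $F\in H^{1,2m}(\mathbb B_{\tau/4},\mathbb C^n)$ with $|F(z)-z|\le C\varepsilon$.*

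*Proof.* Let all elements depend polynomially on a parameter $w\in\mathbb C^n$, with norm

$$\Big\|\sum V_\nu w^\nu\Big\|=\sum\|V_\nu\|\tau^{|\nu|}.$$

Lemma 3.1 applies coefficient by coefficient, with the same constants. We start from $S=z-w$, for which $\mathcal E=\bar\partial z=O(\varepsilon)$.

Suppose $\|S_j-z_j\|\le2\tau$ for each $j$. By (3.1), $\|Q\mathcal E\|\le C\tau\|\mathcal E\|$. Choose $W_j$ for $V=\mathcal E_j$ by Lemma 3.1. Since

$$\mathcal E(S-W)=\mathcal E-Q_SW-\sum W_l\,\partial_l(S-W),$$

we obtain

$$\|\mathcal E(S-W)\|\le C\big(\tau+\varepsilon+\|\mathcal E\|\big)\|\mathcal E\|.$$

Fix $\tau$ small, and then take $\varepsilon\ll\tau$. Each step halves the error, and the corrections sum to $O(\varepsilon)$. So the iteration continues indefinitely.

The parts of $S_j$ and $\partial_lS_j$ free of $e$ converge. Their limits $s_j$ and $\Gamma_{jl}$ are power series in $w$, with coefficients in $H^{1,2m}$ and $L^{2m}$ respectively. They satisfy

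$$s=z-w+\varphi(z,w),\qquad\|\varphi\|\le C\varepsilon,\qquad\bar\partial s_j+\sum_l s_l\,\Gamma_{jl}=0.\tag{3.3}$$

For $|z|<\tau/4$, the map $w\mapsto z+\varphi(z,w)$ is a contraction of $\{|w|\le\tau/2\}$. Let $F(z)$ be its fixed point. Then $|F(z)-z|\le C\varepsilon$, and

$$|F(z)-F(z')|\le2|z-z'|+2\sum_\nu|\varphi_\nu(z)-\varphi_\nu(z')|\,\tau^{|\nu|}.$$

Hence $F\in H^{1,2m}$. Finally, differentiate $s(z,F(z))=0$. By (3.3) this gives $(I-\partial_w\varphi)\,\bar\partial F=0$, so $F$ is holomorphic. ∎

**Lemma 3.3.** *For small $\varepsilon$, $F$ is injective on $\mathbb B_{\tau/16}$.*

*Proof.* Let $\mathcal J$ be a fixed compact set of linear complex structures containing $J_0$ and the values of $J$. Call a real linear map $\ell:\mathbb R^m\to\mathbb C^n$ a *model* if its components are orthonormal $(1,0)$-forms for some element of $\mathcal J$. There is $c>0$ such that all models satisfy $|\ell(y)|\ge c|y|$.

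Say that $F$ is *flat* on $\mathbb B_\rho(x)$ if, for some model $\ell$ and some $L\in GL(n,\mathbb C)$,

$$|L(F(y)-F(x))-\ell(y-x)|\le\sigma\rho,\qquad y\in\mathbb B_\rho(x).$$

We claim that there is $t\in(0,1/2)$ such that, for small $\sigma$ and then small $\varepsilon$, flatness on $\mathbb B_\rho(x)$ implies flatness on $\mathbb B_{t\rho}(x)$.

Suppose this fails along a sequence with $\varepsilon\to0$. Rescale each ball to $\mathbb B_1$, which does not change $[\widetilde J]$. Along a subsequence, the structures converge in $L^2$ to a constant $J_1\in\mathcal J$, and the models converge to a model $\ell$. By (2.6), the normalized maps are bounded in $H^{1,2m}_{\rm loc}$. A subsequence therefore converges locally uniformly to a $J_1$-holomorphic map $G$, with $G(0)=0$ and $|G-\ell|\le\sigma$.

Since $G-\ell$ is $J_1$-pluriharmonic,

$$|DG(0)-\ell|\le C\sigma,\qquad |G(y)-DG(0)y|\le C\sigma|y|^2\quad(|y|\le1/2).$$

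For small $\sigma$, a complex matrix of norm at most $2$ turns $DG(0)$ into a model. If $2Ct<1$, the late terms of the sequence are then flat on $\mathbb B_t$. This contradiction proves the claim.

Take also $\sigma<ct$. By Lemma 3.2, $F$ is flat on $\mathbb B_{\tau/8}(x)$ for every $x\in\mathbb B_{\tau/16}$. Hence it is flat on $\mathbb B_\rho(x)$ for every $\rho=t^j\tau/8$. Flatness on $\mathbb B_\rho(x)$ gives $F(y)\ne F(x)$ when $t\rho\le|y-x|<\rho$, and the lemma follows. ∎

By invariance of domain, $F$ is a holomorphic chart. This proves the first assertion of Theorem 1.1.

## 4. Malgrange coordinates near a sphere

We turn to Theorem 1.2. The set of points lying in no chart is closed. Moreover

$$\rho^{p-m}\int_{\mathbb B_\rho(x)}|\nabla J|^p\longrightarrow0\qquad(\rho\to0)\tag{4.1}$$

for $\mathcal H^{m-p}$-almost every $x$. By Poincaré's inequality, a dilation, and a linear change of variables controlled by $K$, it suffices to prove the following.

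**Proposition 4.1.** *Assume the hypotheses of Theorem 1.2 on $\mathbb B_4$. If $\|J-J_0\|_{H^{1,p}(\mathbb B_4)}\le\lambda^2$ and $\lambda$ is sufficiently small, there is a holomorphic chart about $0$.*

An integer $l=l(n)$ will be fixed in §5. It determines a large integer $L$ in Lemma 4.4. Put $r=1/(2mL)$ and assume $p>m-1/(2L)$. Then

$$d:=m-p+rp\le1/L.$$

We regard $\mathbb B_4$ as part of a large flat torus, and use the Morrey norms

$$\|g\|_{\mathcal M}=\sup_{x,\ \rho\le1}\Big(\rho^{-d}\int_{\mathbb B_\rho(x)}|g|^p\Big)^{1/p},\qquad\|u\|_{\mathcal W}=\|u\|_{L^\infty}+\|\nabla u\|_{\mathcal M}.$$

The space $\mathcal W$ is a Banach algebra contained in $C^r$. Multipliers of order zero are bounded on $\mathcal M$ and $\mathcal W$ [Pe]. We also have

$$\|g\varphi\|_{L^2}\le C\|g\|_{\mathcal M}\|\varphi\|_{H^{1,2}}.\tag{4.2}$$

Indeed, the Riesz potential bound for $\varphi$ and Cauchy–Schwarz give

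$$|\varphi(x)|^2\le C\int|x-y|^{2-m-r}\big(|\varphi|^2+|\nabla\varphi|^2\big)(y)\,dy.$$

Integrate this against $|g|^2$, using $\int_{\mathbb B_\rho(y)}|g|^2\le C\|g\|_{\mathcal M}^2\,\rho^{m-2+2r}$.

As in [HT], a structure near $J_0$ is described by a matrix $A$, with holomorphic functions solving $\partial f/\partial\bar z=A\,\partial f/\partial z$. We first modify $J$ on a small set, by a Hölder truncation of the kind used in [Ma].

**Lemma 4.2.** *There is an almost complex structure $J'$ on the torus whose matrix satisfies $\|A\|_{\mathcal W}\le C\lambda$, and which agrees with $J$ almost everywhere on $\mathbb B_3\setminus\bigcup\mathbb B_{\rho_i}(x_i)$, where*

$$\sum\rho_i^{\,d}\le C\lambda^p.\tag{4.3}$$

*Proof.* Let $u=\chi(J-J_0)$, where $\chi\in C_0^\infty(\mathbb B_4)$ equals $1$ on $\mathbb B_3$. Let $O$ be the open set of $x$ such that

$$\int_{\mathbb B_\rho(x)}|\nabla u|^p>\lambda^p\rho^d\quad\text{for some }\rho\le1.$$

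Vitali's lemma covers $O$ by balls satisfying (4.3).

Take a Whitney decomposition of $O$ into cubes $I$, with partition of unity $\phi_I$. Let $u_I$ be the mean of $u$ on $I$, and put

$$u'=u-\sum\phi_I\,(u-u_I).$$

By Poincaré's inequality the sum converges in $H^{1,p}$. On each $I$, $|\nabla u'|$ is at most a constant times the mean of $|\nabla u|$ over $I$ and its neighbors.

This gives $|\nabla u'|\le C\lambda\operatorname{dist}(\cdot,O^c)^{r-1}$ in $O$, and hence the Morrey bound on balls whose doubles lie in $O$. For any other ball of radius $\rho$, the integral of $|\nabla u'|^p$ is controlled by that of $|\nabla u|^p$ over a ball of radius $C\rho$ centered in $O^c$. So $\|\nabla u'\|_{\mathcal M}\le C\lambda$. Since $u'$ vanishes on an open set, $\|u'\|_{\mathcal W}\le C\lambda$.

The map taking a complex structure to its matrix extends smoothly to all endomorphisms near $J_0$. Let $A$ be its value at $J_0+u'$. ∎

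The next step is Malgrange's [Mal], used also in [HT]. It does not require integrability of $J'$.

**Lemma 4.3.** *There is a diffeomorphism $H=\mathrm{id}+h$ of the torus, with $\|h\|_{L^\infty}+\|Dh\|_{\mathcal W}\le C\lambda$, such that the matrix $B$ of $H_*J'$, with rows $B_j$, satisfies*

$$\|B\|_{\mathcal W}\le C\lambda,\qquad\sum_j\partial B_j/\partial z_j=0.\tag{4.4}$$

*Proof.* We have

$$B\circ H=-(\overline H_{\bar z}-A\overline H_z)^{-1}(H_{\bar z}-AH_z).$$

This is $A-h_{\bar z}$ plus terms of higher order in $(A,Dh)$. By the transformation rule for a divergence, the equation in (4.4) becomes

$$\tfrac14\Delta h=\sum_j\partial A_j/\partial z_j+\operatorname{div}\mathcal R(A,Dh),$$

where $\mathcal R$ is real analytic and vanishes to second order at $0$. Applying $D\Delta^{-1}$ gives a contraction for $Dh$ in a ball of radius $C\lambda$ in $\mathcal W$. ∎

From now on we use the coordinates given by $H$. Since $DH\in C^r\cap H^{1,p}$ is near $I$, the transformed $J$ and $\omega$ satisfy our hypotheses, with $K$ changed by a bounded factor. The bound (4.3) also persists.

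Regard $B$ as a vector-valued $(0,1)$-form for $J_0$. The integrability condition for $J'$ is the vanishing of

$$\mathcal N(B)=\bar\partial_0B-\mathcal Q(B,\nabla B),$$

where $\mathcal Q$ is bilinear with constant coefficients. We have $\|\mathcal N(B)\|_{\mathcal M}\le C\lambda$. Gradients agree almost everywhere on the set where two Sobolev functions agree. So $\mathcal N(B)=0$ almost everywhere on $\mathbb B_{5/2}\setminus\bigcup\mathbb B_{\rho_i}(x_i)$.

**Lemma 4.4.** *There is a sphere $S=\partial\mathbb B_R$, $1\le R\le2$, on which the trace of $J$ is of class $C^l$, with $\|J-J_0\|_{C^l(S)}\le C\lambda$. The bundle $T^{0,1}\cap\mathbb CTS$ is involutive.*

*Proof.* By (4.3) and $d\le1/L$, we can choose $R$ such that $\big|R-|x_i|\big|\ge2\rho_i^{1/L}$ for all $i$. For $j\ge2$, let $U_j$ be the $2^{-j}$-neighborhood of $S$. An exceptional ball meeting $U_j$ has $\rho_i\le2^{-jL}$. These balls therefore have total volume at most $C2^{-jL(m-1)}$.

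It follows that $J$ and $J'$ have the same trace on $S$. Since $p>3$ and $m\ge4$, Hölder's inequality also gives

$$\|\mathcal N(B)\|_{L^2(U_j)}\le C\lambda\,2^{-jL/2}.\tag{4.5}$$

Let $\mathcal K=\bar\partial_0^*\Box^{-1}$, where $\Box$ is the Dolbeault Laplacian of the torus. By (4.4),

$$B=\operatorname{mean}B+\mathcal K\big(\mathcal Q(B,\nabla B)+\mathcal N(B)\big).\tag{4.6}$$

In (4.6), keep the constant term and replace $\mathcal N(B)$ by its product with the characteristic function of $U_j^c$. The contraction principle gives a solution $B^j$ of the new equation, with $\|B^j\|_{\mathcal W}\le C\lambda$. Subtracting the two equations, and using (4.2) and (4.5), we get

$$\|B-B^j\|_{H^{1,2}}\le C\lambda\|B-B^j\|_{H^{1,2}}+C\lambda2^{-jL/2}.$$

Absorbing the first term and using (4.2) once more, we obtain

$$\|B-B^j\|_{H^{1,2}}+\|\mathcal N(B^j)\|_{L^2(U_j)}\le C\lambda\,2^{-jL/2}.\tag{4.7}$$

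In $U_j$ we have $\Box B^j=\bar\partial_0^*\mathcal Q(B^j,\nabla B^j)$. This is a dilation invariant elliptic system in divergence form, with $C^r$ coefficients close to constants. Repeated Schauder estimates give

$$|\nabla^kB^j|\le C_k\lambda\,2^{jk}\quad\text{on }U_{j+1}.\tag{4.8}$$

Interpolate between (4.7) and (4.8) on balls of radius $2^{-j-2}$ centered on $S$. If $L$ is large in terms of $l$ and $n$, then on $S$

$$\sum_{k\le l}|\nabla^k(B^{j+1}-B^j)|+|\mathcal N(B^j)|\le C\lambda\,2^{-j}.$$

Thus $B^j|_S$ converges in $C^l(S)$. The limit is $B|_S$, by (4.7) and the uniform $C^r$ bound. The tangential $(0,1)$-bundle of $B^j$ fails to be involutive by $O(|\mathcal N(B^j)|)$, so the limiting bundle is involutive. ∎

## 5. Extension from the sphere

Rescale so that $S$ is the unit sphere, bounding the ball $\mathbb B$. Let $\theta$ be its standard contact form, and $\bar\partial_b$ its standard tangential operator. Let $\mathcal S^k$ be the space of functions or forms with $k$ horizontal derivatives in $L^2$, so that $\mathcal S^k\subset H^{k/2,2}$. We use two facts from [Fo] and [FS].

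(a) Let $\Box_b^{-1}$ be the partial inverse of $\bar\partial_b^*\bar\partial_b$ on functions. Then $\mathcal K_b=\Box_b^{-1}\bar\partial_b^*$ maps $\mathcal S^k$ to $\mathcal S^{k+1}$.

(b) If $n\ge3$, then $\|u\|_{\mathcal S^1}\le C(\|\bar\partial_bu\|_{L^2}+\|\bar\partial_b^*u\|_{L^2})$ for $(0,1)$-forms $u$.

By Lemma 4.4 and Gray's theorem, a diffeomorphism of $S$ that is $C^{l-1}$-close to the identity takes $TS\cap JTS$ to $\ker\theta$. We make this change of variables in all computations on $S$. The CR structure of $J$ then consists of the vectors $Z+\phi Z$, where $Z$ is a standard $(0,1)$-vector, $\phi Z$ is a standard $(1,0)$-vector, and $\|\phi\|_{C^{l-2}}\le C\lambda$. Put

$$D_bf=\bar\partial_bf+\partial_bf\circ\phi.$$

For $n\ge3$ the next lemma is a perturbative case of Boutet de Monvel's embedding theorem [Bou].

**Lemma 5.1.** *If $l=l(n)$ is large, there are $f_1,\dots,f_n$ on $S$ with $\|f_j-z_j\|_{C^3}\le C\lambda$ and $\bar\partial_b^*D_bf_j=0$. If $n\ge3$, then $D_bf_j=0$.*

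*Proof.* By (a), the equation $f_j=z_j-\mathcal K_b(\partial_bf_j\circ\phi)$ is solved by a Neumann series in $\mathcal S^{l-2}\subset C^3$. The form $u=D_bf_j$ then satisfies $\bar\partial_b^*u=0$.

Involutivity gives $\|\bar\partial_bu\|_{L^2}\le C\lambda\|u\|_{\mathcal S^1}$. For $n\ge3$ and small $\lambda$, (b) forces $u=0$. ∎

We extend the $f_j$ by solving a Dirichlet problem. Being a Sobolev map, $J$ induces the same orientation almost everywhere, namely that of $J_0$. Since $\omega$ tames $J$ on every complex hyperplane, $i\xi\wedge\bar\xi\wedge\omega^{n-1}\ge c|\xi|^2dV$ for $(1,0)$-forms $\xi$. So, with $d^c=i(\bar\partial-\partial)$,

$$d(d^cf\wedge\omega^{n-1})=0\tag{5.1}$$

is a real, uniformly elliptic equation in divergence form. Holomorphic functions solve it.

Let $\alpha=\alpha(n,K)\in(0,1)$ be a De Giorgi–Nash exponent for equations with these ellipticity bounds, valid up to the boundary for $C^1$ data [GT]. We complete the choice of $p_0$:

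$$p_0=m-\min\big(1/(2L),\,2\alpha\big).\tag{5.2}$$

**Lemma 5.2.** *For $C^3$ boundary data, the equation*

$$dd^cf\wedge(\omega^{1,1})^{n-1}=0\tag{5.3}$$

*has a solution $f\in H^{2,2}(\mathbb B)\cap H^{1,q}(\mathbb B)$, where $q=2p/(p-2)$.*

*Proof.* The equation has the form $\operatorname{div}(a\nabla f)+b\cdot\nabla f=0$, with real coefficients. Here $a\in L^\infty\cap H^{1,p}$ is uniformly elliptic and $b\in L^p$. When $n=2$ it is (5.1), so $b=0$.

Mollify $a$ and $b$ and solve the resulting Dirichlet problems. The solutions are uniformly bounded, by the maximum principle. Apply the energy estimate to their derivatives along vector fields tangent to $S$, and recover the second normal derivative from the equation. This gives, uniformly in the mollification,

$$\|f\|_{H^{2,2}}\le C\big\|(1+|\nabla a|+|b|)(1+|\nabla f|)\big\|_{L^2}\le C\big(1+\|\nabla f\|_{L^q}\big).\tag{5.4}$$

If $n\ge3$, then $q\le4$, and $\|\nabla f\|_{L^4}^2\le C\|f\|_{L^\infty}\|f\|_{H^{2,2}}$.

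If $n=2$, the solutions are uniformly bounded in $C^\alpha(\overline{\mathbb B})$. Nirenberg's inequality [Ni] gives

$$\|\nabla f\|_{L^{2/t}}\le C\|f\|_{C^\alpha}^{1-t}\|f\|_{H^{2,2}}^{t},\qquad t=\frac{1-\alpha}{2-\alpha},$$

and $q<2/t$ because $p>4-2\alpha$.

In both cases (5.4) yields a uniform bound, and we pass to the limit. ∎

Let $F=(f_1,\dots,f_n)$ be the extension of the functions of Lemma 5.1. To see that it is holomorphic we use a Bochner identity, as in Siu's treatment of harmonic maps with CR boundary values [Siu]. When $n=2$, the identity also proves that the boundary values are CR.

**Lemma 5.3.** *The map $F$ is holomorphic.*

*Proof.* Let $f=f_j$, $u=D_bf$ and $v=\bar\partial f$. By Lemma 5.2, $v\in H^{1,2}(\mathbb B)$. Since $N=0$, the form $\eta=dv$ has type $(1,1)$. By (5.3) it is primitive for $\omega^{1,1}$. If $n\le3$, or if $\omega$ is $J$-invariant, the Hodge–Riemann relations give

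$$\eta\wedge\bar\eta\wedge\omega^{n-2}=\eta\wedge\bar\eta\wedge(\omega^{1,1})^{n-2}\le-c|\eta|^2\,dV.\tag{5.5}$$

This is the only use of $J$-invariance.

On $S$, the form $v$ takes the value $u(Z)$ on $Z+\phi Z$ and vanishes on the conjugate vectors. So its pull-back to $S$ is $a\theta+w$, where $a\in H^{1/2,2}(S)$, the form $w\in C^2$ annihilates the Reeb field, and

$$\|w-u\|_{\mathcal S^1}\le C\lambda\|u\|_{\mathcal S^1}.\tag{5.6}$$

We can approximate $v$ in $H^{1,2}$ by $C^2$ forms with pull-backs $a_\nu\theta+w$, where $a_\nu\to a$ in $H^{1/2,2}$. This justifies the uses of Stokes' theorem below.

If $n\ge3$, then $w=0$, and

$$\int_{\mathbb B}\eta\wedge\bar\eta\wedge\omega^{n-2}=\int_S|a|^2\,\theta\wedge d\theta\wedge\omega^{n-2}\ge c\|a\|_{L^2}^2.\tag{5.7}$$

The inequality holds because, on $\ker\theta$, the form $d\theta$ is a positive $(1,1)$-form and $\omega$ is taming.

If $n=2$, then

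$$\int_{\mathbb B}\eta\wedge\bar\eta=\int_S|a|^2\theta\wedge d\theta+2\operatorname{Re}\int_Sa\,\theta\wedge d\bar w+\int_Sw\wedge d\bar w=:\mathcal I(a,w).$$

The Hermitian form $\mathcal I$ is bounded on $L^2\times\mathcal S^1$. Indeed, the middle term contains only horizontal derivatives of $w$. In the last term, write the Reeb field as a bracket of horizontal fields and integrate by parts.

We evaluate $\mathcal I(a,u)$. The equation $\bar\partial_b^*u=0$ means that

$$\bar u=g\,(z_1dz_2-z_2dz_1),$$

where $g=\sum g_k$ is a sum of homogeneous holomorphic polynomials. Hence $d\bar u=\sum(k+2)g_k\,dz_1\wedge dz_2$, and $\theta\wedge d\bar u=0$ on $S$. Stokes' theorem in the standard ball gives

$$\int_Su\wedge d\bar u=4\sum(k+2)^2\int_{\mathbb B}|g_k|^2=2\sum(k+2)\|g_k\|_{L^2(S)}^2\ge c\|u\|_{\mathcal S^1}^2 .$$

By (5.6), for small $\lambda$,

$$\mathcal I(a,w)\ge c\big(\|a\|_{L^2}^2+\|u\|_{\mathcal S^1}^2\big).\tag{5.8}$$

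Comparing (5.7) or (5.8) with (5.5), we find that $dv=0$ and that $v$ pulls back to $0$ on $S$. So $\bar v=d\psi$ for a holomorphic $\psi\in H^{1,2}_0(\mathbb B)$. Finally

$$c\int|d\psi|^2\le\int i\,d\psi\wedge d\bar\psi\wedge\omega^{n-1}=0,$$

so $v=0$. ∎

It remains to invert $F$. The construction of a Sobolev inverse below follows Ball [Ba].

**Lemma 5.4.** *The map $F$ is a holomorphic chart on $\mathbb B$.*

*Proof.* The components of $F$ solve (5.1), so $F\in C^\alpha(\overline{\mathbb B})$. Since $F|_S$ is $C^2$-close to the identity, $F(S)$ bounds a convex domain $D$. By the strong maximum principle, $F(\mathbb B)\subset D$. Thus $F:\mathbb B\to D$ is proper, of degree $1$.

*Higher integrability.* Let $a$ be the coefficient matrix of (5.1), and let $M\in L^p$ be the maximal function of $1+|\nabla a|$. Fix a compact subset of $\mathbb B$, and for $x$ in it put $\rho_x=c/M(x)$. For almost every $x$, the mean of $|a-a(x)|$ over $\mathbb B_\rho(x)$ is at most $C\rho/\rho_x$.

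Compare $F$ on $\mathbb B_\rho(x)$ with the solution of the equation frozen at $x$. By Meyers' reverse Hölder inequality, the mean square error in the gradient is at most $C(\rho/\rho_x)^\kappa$ times the mean of $|DF|^2$ over $\mathbb B_{2\rho}(x)$, for some $\kappa>0$. These factors decrease geometrically over dyadic scales. Campanato's iteration [Gi] therefore gives

$$|DF(x)|\le C\rho_x^{-1}\operatorname{osc}_{\mathbb B_{\rho_x}(x)}F\le C\,M(x)^{1-\alpha}.$$

So $F\in H^{1,P}_{\rm loc}$ with $P=p/(1-\alpha)$, and $P>m$ by (5.2).

*A Sobolev inverse.* The area and degree formulas now apply, and $F$ maps null sets to null sets. Since $\det DF\ge0$, almost every $y\in D$ has exactly one preimage $G(y)$. For a test $(m-1)$-form $\psi$ on $D$,

$$\int_DG_i\,d\psi=\int_{\mathbb B}x_i\,F^*d\psi=-\int_{\mathbb B}dx_i\wedge F^*\psi .$$

Where $\det DF=0$, the complex linear map $DF$ has real rank at most $m-2$, so $F^*\psi=0$. It follows that $G\in H^{1,1}_{\rm loc}$, with $DG=(DF)^{-1}\circ G$.

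Let $\omega_0$ be the standard Kähler form. By (1.3), $|DG|^2dV\le C\,G^*\omega\wedge\omega_0^{n-1}$. The right side is locally integrable, because $\omega\wedge F^*\omega_0^{n-1}$ is. So $G\in H^{1,2}_{\rm loc}$.

*Continuity of the inverse.* On almost every complex line, the restriction $g$ of $G$ lies in $H^{1,2}_{\rm loc}$ and satisfies $|Dg|^2\le Cg^*\omega$. Mollifications of $\omega$ are closed and uniformly bounded. So for each $x_0$ they have primitives bounded by $C|x-x_0|$. Their compositions with $G$ converge almost everywhere to $\omega\circ G$. On almost every line, Stokes' theorem thus gives

$$\int\chi^2|Dg|^2\le C\int|d\chi|^2,\qquad\int_{\Delta}|Dg|^2\le C\Big(\int_{\partial\Delta}|Dg|\Big)^2,$$

for cutoffs $\chi$ and for discs $\Delta$ with any center and almost every radius.

By Morrey's lemma, these restrictions are locally Hölder continuous, with bounds independent of the line. So $G$ has a continuous representative $D\to\mathbb B$, and $F\circ G=\mathrm{id}$. The image of $G$ is open, by invariance of domain. It is closed in $\mathbb B$, being the fixed point set of $G\circ F$. Hence it is all of $\mathbb B$, and $F$ is a homeomorphism. ∎

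Composing with the $C^1$ diffeomorphism $H$ of Lemma 4.3 gives a chart about the original point. This proves Proposition 4.1 and Theorem 1.2.

## 6. Examples

We first complete the proof of Theorem 1.1.

**Proposition 6.1.** *For $n\ge2$ there is a bounded, formally integrable $J$ on $\mathbb R^{2n}$ that lies in $H^{s,p}_{\rm loc}$ whenever $sp<2n$, and for which every continuous holomorphic germ at $0$ is constant.*

*Proof.* Let $J$ be the pull-back of $J_0$ by $x\mapsto x/|x|^2$. It is smooth off $0$ and homogeneous of degree $0$, which gives the stated regularity. In particular $J\in H^{1,2}_{\rm loc}$. So $N$ is a locally integrable function, and it vanishes off $0$.

A continuous holomorphic germ at $0$ corresponds to a bounded holomorphic function outside a ball in $\mathbb C^n$. This is constant, by the theorems of Hartogs and Liouville. ∎

The exceptional set in Theorem 1.2 cannot be omitted, even in the Kähler case.

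**Proposition 6.2.** *On $\mathbb R^6$ there is a pair $(J,\omega)$, with $\omega$ invariant under $J$, that locally satisfies the hypotheses of Theorem 1.2 for one $K$ and all $p<6$, and has no holomorphic chart about $0$.*

*Proof.* The hypersurface $V=\{z_1^2+z_2^2+z_3^2+z_4^3=0\}\subset\mathbb C^4$ is normal and is singular at $0$. Its link is diffeomorphic to $S^5$ [Br]. Since $V$ is weighted homogeneous, $V\setminus0$ carries a Kähler cone metric [BG].

Identify this cone radially with $\mathbb R^6\setminus0$. The complex structure $J$ and the Kähler form $\omega$ then have smooth coefficients, homogeneous of degree $0$. So (1.3) holds, both lie in $H^{1,p}_{\rm loc}$ for $p<6$, and $N=0$ and $d\omega=0$ hold across the origin.

A chart about $0$ would be a homeomorphism of $(V,0)$ onto a germ of $\mathbb C^3$, holomorphic off $0$. By normality it would be biholomorphic, which is impossible. ∎
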